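\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,geometry}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}

\DeclareMathOperator{\vol}{Vol}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\MA}{MA}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Mah}{Mah}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\tr}{tr}
\newcommand{\FS}{\omega_{\mathrm{FS}}}
\newcommand{\K}{\mathsf K}
\newcommand{\A}{\mathcal A}
\newcommand{\CC}{\mathcal C}
\newcommand{\Mb}{\overline{\mathcal M}}
\newcommand{\PP}{\mathbb P}

\begin{document}

\title{Projective moduli of polarized cscK surfaces in the controlled cone}
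\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that polarized constant scalar curvature K\"ahler (cscK) surfaces in the controlled cone have a projective moduli space. Its points are the cscK orbifolds that are flat limits of smooth controlled surfaces, its topology is the Gromov--Hausdorff topology, and the CM line bundle is ample on it. We also prove the Yau--Tian--Donaldson conjecture, in its original form, in the controlled cone. As an application we obtain cscK metrics whose degeneration is not $\mathbb Q$-Gorenstein.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

A smooth polarized surface $(X,L)$ is called \emph{controlled} if
\begin{equation}\label{controlled}
c_1(X)\cdot L>0,\qquad 3\,c_1(X)^2\,L^2>2\,(c_1(X)\cdot L)^2 .
\end{equation}
On a del Pezzo surface this defines an explicit open cone of polarizations around $-K_X$. In this cone the Sobolev constant of a cscK metric is bounded a priori \cite{CLW}, so sequences of such metrics converge to orbifolds \cite{TV2}. Zhang and Zhou \cite{ZZ} proved that the convergence takes place in a Hilbert scheme, and that the smooth cscK surfaces with finite automorphism group form a separated algebraic space. They asked whether its Gromov--Hausdorff compactification is a projective moduli space \cite[\S 8.3]{ZZ}. We show that it is, and we do not need to restrict the automorphism groups.

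\subsection{Main results}
Let $\mathcal K(P)$ be the class of controlled surfaces with Hilbert polynomial $P$. We replace $L$ by $kL$, where $k$ is any multiple of an integer depending only on $P$. Let $H\subset\mathrm{Hilb}(\PP^N)$ parametrize the members of $\mathcal K(P)$, embedded by $|L|$. Let $Z$ be the open subset of $\overline H$ consisting of the normal, nondegenerate surfaces $X_z$ with $H^i(X_z,\mathcal O(1))=0$ for $i>0$. We give $Z$ its weakly normal reduced structure, which does not change its points or its topology. The group $G=\mathrm{SL}(N+1)$ acts on $Z$ and on the CM line bundle $\lambda$, which is recalled in Section~\ref{sec:CM}.

We call $z\in Z$ a \emph{cscK point} if $X_z$ has at worst quotient singularities and $c_1(\mathcal O(1))$ contains an orbifold cscK metric. Put
\[
U=\{z\in Z:\ \overline{Gz}\text{ contains a cscK point}\}.
\]

\begin{theorem}\label{thm:moduli}
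\begin{enumerate}[(1)]
\item The set $U$ is Zariski open and has a good quotient $p:U\to\Mb$. The variety $\Mb$ is projective, and $\lambda$ descends to an ample $\mathbb Q$-line bundle on it.
\item The closed orbits in $U$ are exactly the orbits of cscK points. At such a point the cscK metric is unique up to automorphisms.
\item A point of $H$ lies in $U$ if and only if it is K-semistable. On the normalization of $\overline U$, the preimage of $U$ is the set where some invariant section of a positive power of $\lambda$ is nonzero.
\item A sequence of smooth cscK surfaces converges in $\Mb$ if and only if the metrics converge in the polarized Cheeger--Gromov sense, and the two limits agree.
\end{enumerate}
\end{theorem}

The variety $\Mb$ may be reducible or empty. Part (3) describes $U$ in purely algebraic terms. As usual, Gromov--Hausdorff limits are understood to remember the complex structure and the polarization.

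\begin{corollary}\label{cor:problem}
The smooth cscK surfaces in $\mathcal K(P)$ with finite automorphism group form a Zariski open subset of $\Mb$. Its closure is a projective variety homeomorphic to their Gromov--Hausdorff compactification.
\end{corollary}

The second theorem identifies the smooth surfaces that occur.

\begin{theorem}\label{thm:YTD}
Let $(X,L)$ be a controlled surface.
\begin{enumerate}[(1)]
\item The class $c_1(L)$ contains a cscK metric if and only if $(X,L)$ is K-polystable.
\item The following are equivalent: $(X,L)$ is K-semistable; its Mabuchi energy is bounded below; it has a test configuration whose central fibre is a cscK orbifold. This orbifold is then unique.
\end{enumerate}
\end{theorem}

The families in Theorem~\ref{thm:moduli} are not assumed to be $\mathbb Q$-Gorenstein, and this generality is needed. The next result gives an example of the kind sought in \cite[\S 8.2]{ZZ}.

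\begin{theorem}\label{thm:example}
The K\"ahler--Einstein orbifold $Y=(\PP^1\times\PP^1)/\mathbb Z_3$, for the diagonal action, is the Gromov--Hausdorff limit of smooth controlled cscK surfaces $X_j$ with a fixed Hilbert polynomial. One has $K_{X_j}^2=2$ and $K_Y^2=8/3$, so no $\mathbb Q$-Gorenstein family contains both $X_j$ and $Y$.
\end{theorem}

For $L=-K_X$, the existence theorem goes back to Tian \cite{Ti}, and the compact moduli spaces were constructed by Odaka--Spotti--Sun \cite{OSS}. Smoothable K\"ahler--Einstein Fano varieties of any dimension were treated in \cite{SSY,LWX,Od}. For general polarizations, the smooth cscK manifolds form a complex analytic moduli space \cite{FS,DN}; see \cite{Do,De} for results towards its algebraicity. Smoothings of singular cscK spaces were studied in \cite{BR,PTT}, in $\mathbb Q$-Gorenstein families and under hypotheses that exclude continuous automorphisms.

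Existence of a cscK metric is now known to be equivalent to \emph{uniform} K-stability, by Trusiani \cite{Tr}, following \cite{CC,Li}; see also \cite{BJ,DZ}. For K-polystability itself, J.~Liu has proposed a counterexample in dimension five, which is discussed by Tian and K.~Zhang \cite{TZ}. They also exhibit a K-semistable toric surface whose Mabuchi energy is unbounded below. So Theorem~\ref{thm:YTD}(2) does not hold for all surfaces. In the controlled cone, H.~Li, Wang and Zheng \cite[\S 6]{LWZ} proved that existence propagates from one cscK class through real classes that are cohomologically K-polystable. Theorem~\ref{thm:YTD} assumes stability of a single class, and needs no initial solution.

\subsection{Ideas of the proof}
In the Fano case one deforms the cone angle of a K\"ahler--Einstein metric. We use a different family of equations. Given a base metric, we prescribe $S-\bar S$ to be a small bounded function of the velocity of the geodesic that leads back to the base. This is a smooth version of Ekeland's variational principle. On a K-semistable surface the equation is solvable by degree theory, and moving the base produces \emph{connected} sets of metrics with almost constant scalar curvature. We extend the compactness theorems of \cite{TV2,ZZ} to such metrics. This proves Theorem~\ref{thm:YTD}(1).

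For the moduli space, the main point is to show that if smooth surfaces converge \emph{algebraically} to a cscK orbifold, then their almost cscK metrics converge to the metric of that orbifold. We first prove an almost lower bound for the Mabuchi energy on the nearby fibres. It adapts the semicontinuity argument of Pan--T\^o--Trusiani \cite{PTT}; in dimension two the Gauss map replaces their $\mathbb Q$-Gorenstein hypothesis. The bound shows that one end of our connected set stays near the orbifold. A continuity argument in a Luna slice, modelled on \cite{SSY,LWX}, then shows that the whole set does. This gives charts on $\Mb$. Ampleness follows from the Weil--Petersson formula of Fujiki--Schumacher \cite{FS}, applied on each stratum.

\subsection{Outline of the paper}
Section~\ref{sec:prelim} collects known results. Section~\ref{sec:almost} constructs almost cscK metrics, and Section~\ref{sec:compact} proves their compactness. Section~\ref{sec:CM} studies cscK orbifolds and proves Theorem~\ref{thm:YTD}(1). Section~\ref{sec:smoothing} treats smoothings. Section~\ref{sec:moduli} constructs $\Mb$ and completes the proofs of Theorems~\ref{thm:moduli} and~\ref{thm:YTD}. Section~\ref{sec:discussion} contains the example and some questions.

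\subsection*{Notation and conventions}
\begin{itemize}
\item $dd^c=\frac{\sqrt{-1}}{2\pi}\partial\bar\partial$, $\omega\in c_1(L)$, $\Ric(\omega)\in c_1(X)$, $S=\tr_\omega\Ric(\omega)$ and $\Delta=\tr_\omega dd^c$.
\item $V=L^2$, $\mu=c_1(X)\cdot L/V$ and $\bar S=2\mu$. We write $\omega_u=\omega+dd^cu$ and $\MA(u)=\omega_u^2/V$.
\item $\A_\epsilon$ is the set of smooth K\"ahler metrics in $c_1(L)$ with $\sup|S-\bar S|\le\epsilon$. We write $\A_\epsilon(z)$ when the surface is $X_z$.
\item An orbifold has isolated singular points. We put $\K=\mathrm{SU}(N+1)$.
\end{itemize}

\section{Preliminaries}\label{sec:prelim}

\subsection{The controlled cone}

\begin{lemma}\label{lem:sob}
The surfaces in $\mathcal K(P)$ are rational. There are $\epsilon_*,C>0$ such that every metric in $\A_{\epsilon_*}$ on such a surface satisfies
\[
\|f\|_{L^4}^2\le C(\|\nabla f\|_{L^2}^2+\|f\|_{L^2}^2),\qquad \int|\Rm|^2\le C,\qquad \vol B(x,r)\ge C^{-1}r^4\quad(r\le1).
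\]
\end{lemma}

\begin{proof}
All plurigenera vanish and $c_1^2>0$. Hence $X$ is rational and $1\le c_1^2\le9$. Let $s$ be the Riemannian scalar curvature. The Yamabe constant of a K\"ahler surface satisfies $Y^2\ge96\pi^2c_1^2-2\int s^2$ \cite{CLW}. For constant $s$ the right side equals $32\pi^2(3c_1^2-2(c_1\cdot L)^2/L^2)>0$. So for small $\epsilon_*$ we have $s>0$, and $Y$ has a positive lower bound. This gives the Sobolev inequality, which implies the volume bound. The curvature bound follows from the Chern--Weil formulas.
\end{proof}

\subsection{Energy functionals}
Let $X$ be a smooth surface or an orbifold. For a bounded $\omega$-psh function $u$ put
\[
E(u)=\frac1{3V}\int u\,(\omega^2+\omega\wedge\omega_u+\omega_u^2),\qquad \Ent(u)=\int\log\frac{\omega_u^2}{\omega^2}\,\MA(u),
\]
\begin{equation}\label{mabuchi}
M(\omega,\omega_u)=\Ent(u)-\frac1V\int u\,\Ric(\omega)\wedge(\omega+\omega_u)+2\mu E(u).
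\end{equation}
This is the Mabuchi energy. It is a cocycle in its two arguments, and we write $M(u)$ when $\omega$ is fixed. Put $I(u,u')=\int(u-u')(\MA(u')-\MA(u))$ and $I(u)=I(u,0)$. Let $d(\omega_u,\omega_{u'})$ be the Darvas $d_1$-distance between $u$ and $u'$, normalized so that $E(u)=E(u')$. We use the following facts.

\begin{enumerate}[(F1)]
\item If $E(u)=E(u')$, then $d\le\osc(u-u')$, and $d$ is comparable, with universal constants, to $\int|u-u'|(\MA(u)+\MA(u'))$. In particular $I\le Cd$. The psh geodesic $u_t$ from $u_0$ to $u_1$ has constant speed, $E$ is affine along it, and $|u_t-u_0|\le t\sup|u_1-u_0|$. See \cite{Da1}, and \cite{Da2,DG} for singular $X$.
\item $M$ is convex along psh geodesics. See \cite{BB,BDL1}, and \cite[\S4]{PTT} for klt varieties.
\item Let $X,\omega,\omega'$ be smooth, and let $v$ be the initial velocity of the normalized geodesic from $\omega$ to $\omega'$. Then $\int v\,\MA(0)=0$ and $\int|v|\MA(0)=d(\omega,\omega')$ \cite{Da1}. Also $M(\omega,\omega')\ge-\int v\,(S(\omega)-\bar S)\MA(0)$ \cite{BB}. Hence $M(\omega,\omega')\ge-\epsilon\,d(\omega,\omega')$ if $\omega\in\A_\epsilon$.
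\item A test configuration of a smooth $(X,L)$ gives a ray of Fubini--Study potentials $\varphi_t$ with $\osc\varphi_t\le At+O(1)$. Here $A$ depends only on its exponent and weights. The limit of $M(\varphi_t)/t$ is at most the suitably normalized Donaldson--Futaki invariant, with equality if the central fibre is reduced \cite{BHJ}.
\item If $(X,L)$ is smooth and K-semistable, then for every $\delta>0$ there is $C_\delta$ with $M(\omega,\cdot)\ge-\delta\,d(\omega,\cdot)-C_\delta$.
\end{enumerate}

For (F5), the theorems of Li \cite{Li} and Trusiani \cite{Tr} show that $M$ has nonnegative slope on every finite energy geodesic ray; see \cite[Corollary 2.3]{TZ}. If the inequality failed, (F2) and the compactness of potentials of bounded entropy \cite{BBEGZ} would produce a unit speed ray of slope at most $-\delta$.

We also use \eqref{mabuchi} with $\omega=\FS$ on a normal surface $X\subset\PP^N$, integrating over the regular part. Here
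\[
\theta=3\FS-\Ric(\FS)\ge0
\]
is the pull-back of the Fubini--Study form under the Gauss map $X^{\mathrm{reg}}\to\PP(\Lambda^3\mathbb C^{N+1})$. It is smooth on a resolution of that map. A general hyperplane section avoids the singular points, and a bounded potential puts no mass on curves. Therefore
\begin{equation}\label{mass}
\int_{X^{\mathrm{reg}}}\theta\wedge\omega_u=(K_X+3L)\cdot L\qquad\text{for all bounded $\FS$-psh }u.
\end{equation}
If $X$ carries an orbifold metric $\omega'$, the cocycle identity still holds for $\omega'$, $\FS$ and $\omega_u$. Indeed $\FS$ is smooth in the orbifold charts, and $f=\log(\FS^2/\omega'^2)$ is quasi-psh there with an isolated logarithmic pole. The identity is the integration by parts $\int f(\omega_u^2-\FS^2)=\int u\,dd^cf\wedge(\FS+\omega_u)$.

The theorems of Matsushima--Lichnerowicz and Futaki use only integration by parts and linear elliptic theory, so they hold on compact orbifolds. In particular the stabilizer $G_c$ of a cscK point is reductive.

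\subsection{Slices}\label{sec:slices}
Let $c\in Z$ have reductive stabilizer. By \cite{AHR} there is an affine $G_c$-variety $W$ with a fixed point, also denoted $c$, and an \'etale $G$-map
\[
G\times^{G_c}W\to Z,\qquad[1,c]\mapsto c.
\]
We call $W$ a \emph{slice}, and write $X_w$ for the surface determined by $w\in W$. Let $\pi:W\to Q=W/\!\!/G_c$ be the quotient. By the Kempf--Ness theorem, for each Euclidean neighbourhood $O$ of $c$ in $W$ there is a neighbourhood of $\pi(c)$ over which every orbit meets $O$.

\section{Almost cscK metrics}\label{sec:almost}

The result of this section does not use \eqref{controlled}.

\begin{proposition}\label{prop:continuum}
Let $(X,L)$ be a smooth K-semistable polarized surface. Let $\omega_0,\omega_1\in c_1(L)$ be K\"ahler metrics and let $\epsilon\in(0,1)$. Then there is a subset of $\A_{2\epsilon}$, connected in the $C^2$ topology, which contains metrics $\omega_0',\omega_1'$ with
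\begin{equation}\label{penal}
M(\omega_i,\omega_i')+\epsilon\,d(\omega_i,\omega_i')\le2\epsilon,\qquad i=0,1.
\end{equation}
\end{proposition}

\begin{proof}
Put $\omega=\omega_0$ and $b_\tau=(1-\tau)\omega_0+\tau\omega_1$. Let $\mathcal H$ be the set of $\varphi\in C^{3,1/2}$ with $\omega_\varphi>0$ and $\int\varphi\,\omega^2=0$. Let $v=v(\varphi,\tau)$ be the initial velocity of the normalized geodesic from $\omega_\varphi$ to $b_\tau$.

The map $v$ is continuous from the $C^2$ topology to $L^1$. Indeed, $v$ is the infimum of the difference quotients of the geodesic, and these depend continuously on the end points in the sup norm. So $\limsup v(\varphi_i,\tau_i)\le v(\varphi,\tau)$ pointwise when $(\varphi_i,\tau_i)\to(\varphi,\tau)$. The velocities are uniformly bounded and have mean zero, so they converge in $L^1$.

We study the equation
\begin{equation}\label{eq:path}
S(\omega_\varphi)-\bar S=s\,(\tr_{\omega_\varphi}\omega-2)+a\Big(h-\int h\,\MA(\varphi)\Big).
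\end{equation}
The parameters $(s,a,\tau)$ move along the broken line
\[
(1,0,0)\to(1,\epsilon,0)\to(0,\epsilon,0)\to(0,\epsilon,1).
\]
The function $h$ will be smooth and will satisfy
\begin{equation}\label{hcond}
|h|\le1,\qquad\int|v|\,|h+\tanh v|\,\MA(\varphi)\le1 .
\end{equation}

\emph{Step 1: a priori bounds.} Let $\varphi$ be a smooth solution, with $h$ satisfying \eqref{hcond}. Let $J_\omega$ be the functional with $J_\omega(0)=0$ and differential $(\tr_{\omega_\varphi}\omega-2)\MA(\varphi)$. It is convex along geodesics \cite{BB}, and $J_\omega\ge I/3\ge C^{-1}d(\omega,\cdot)-C$. By (F3) and this convexity,
\[
(M+sJ_\omega)(b_\tau)\ge(M+sJ_\omega)(\varphi)-a\int vh\,\MA(\varphi).
\]
Since $x\tanh x\ge|x|-1$, we obtain
\begin{equation}\label{apriori}
(M+sJ_\omega)(\varphi)+a\,d(\omega_\varphi,b_\tau)\le(M+sJ_\omega)(b_\tau)+2a .
\end{equation}
On the broken line either $s=1$ or $a=\epsilon$. So $M(\varphi)\le-c\,d(\omega,\omega_\varphi)+C$ with $c>0$. By (F5), $d(\omega,\omega_\varphi)$ is bounded, and then so is $\Ent(\varphi)$.

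Chen and Cheng \cite{CC} bound $\varphi$ in $W^{4,q}$, and $F=\log(\omega_\varphi^2/\omega^2)$ in $W^{2,q}$, for every $q<\infty$ and every solution of $\Delta_\varphi F=-f+\tr_{\omega_\varphi}\eta$. Their bound depends only on $\sup|f|$, $\sup|\eta|$, the entropy and the background. Hence there is $B$, independent of $h$, such that $\|\varphi\|_{C^{3,1/2}}\le B$ and $\omega_\varphi\ge B^{-1}\omega$.

\emph{Step 2: degree.} Let $\mathcal D\subset\mathcal H$ be the open set defined by $\|\varphi\|_{C^{3,1/2}}<2B$ and $\omega_\varphi>(2B)^{-1}\omega$. Its closure is compact in $C^2$. So the functions $\tanh v(\varphi,\tau)$, for $\varphi\in\overline{\mathcal D}$, form a compact subset of $L^1$. For small $\sigma>0$, the heat flow regularization
\[
h(\varphi,\tau)=-e^{\sigma\Delta_\omega}\tanh v(\varphi,\tau)
\]
therefore satisfies \eqref{hcond} on all of $\overline{\mathcal D}\times[0,1]$.

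For $\varphi\in\overline{\mathcal D}$ solve the linear equation
\[
\Delta_\varphi F=\tr_{\omega_\varphi}\Ric(\omega)-\bar S-s(\tr_{\omega_\varphi}\omega-2)-a\Big(h-\int h\MA(\varphi)\Big),\qquad\int e^F\omega^2=V.
\]
By Yau's theorem, define $T\varphi\in\mathcal H$ by $\omega_{T\varphi}^2=e^F\omega^2$. The map $T$ is continuous and has bounded image in $C^{5,1/2}$, so it is compact. Its fixed points are the solutions of \eqref{eq:path} in $\overline{\mathcal D}$. They are smooth, and by Step 1 none lies on $\partial\mathcal D$.

At $(1,0,0)$, equation \eqref{eq:path} is the twisted cscK equation. It has a solution by \cite{CC}, since $M+J_\omega$ is coercive by (F5). The solution is unique \cite{BB}, and its linearization is injective modulo constants \cite{Ch}. So the Leray--Schauder degree is $\pm1$ along the whole broken line. By the Leray--Schauder continuation theorem, some connected set of solutions with $s=0$ and $a=\epsilon$ meets both $\tau=0$ and $\tau=1$. These solutions lie in $\A_{2\epsilon}$, and \eqref{apriori} gives \eqref{penal}.
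\end{proof}

\section{Compactness of almost cscK metrics}\label{sec:compact}

In this section all metrics lie in $\A_{\epsilon_*}$, on surfaces in $\mathcal K(P)$. We follow the scheme of \cite{TV2,CW}. These metrics satisfy no equation, so we apply the results for cscK metrics only to limits. We need two such results.

\begin{enumerate}[(T1)]
\item Suppose a cscK metric on a surface has an isolated singular point $x$. Assume that near $x$ the curvature is in $L^2$, the Sobolev inequality holds, and $\vol B(x,r)\le\Theta r^4$. Then a punctured neighbourhood of $x$ is a finite union of punctured cones over space forms $S^3/\Gamma$, and each extends to a smooth orbifold \cite[\S\S5--6]{TV2}.
\item Suppose a complete scalar-flat K\"ahler orbifold surface has finitely many singular points and curvature in $L^2$, and satisfies $\|f\|_{L^4}\le C\|\nabla f\|_{L^2}$. Then $\vol B(y,R)\le\theta_0R^4$ for some $\theta_0$. See \cite[Theorems 1.1 and 2.5]{TV3}, together with the $\epsilon$-regularity theorem of \cite{TV1}.
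\end{enumerate}

\subsection{Local regularity}
Let $\varrho(x)$ be the supremum of the radii $r\le1$ with the following property: some holomorphic chart centred at $x$ has the ball of radius $r$ as its image, and in it the metric $g$ is within $1/100$ of the Euclidean one in the scale invariant $C^{1/2}$ norm.

In such a chart $\Delta\log\det g=-S$ is bounded. Linear theory gives interior $W^{2,q}$ bounds on $\log\det g$ for all $q$. Regularity for the Monge--Amp\`ere equation then gives such bounds on $g$. So where $\varrho$ is bounded below, a sequence of metrics subconverges in $C^{1,1/2}$, and the complex structures converge smoothly. If the oscillation of $S$ tends to zero, the limit is a smooth cscK metric. Put $e(x,r)=\int_{B(x,r)}|\Rm|^2$.

\begin{lemma}\label{lem:epsreg}
There are $\epsilon_0,c>0$ such that $r\le1$ and $e(x,r)\le\epsilon_0$ imply $\varrho(x)\ge cr$.
\end{lemma}

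\begin{proof}
Otherwise there are balls $B(x_j,r_j)$ with $e(x_j,r_j)\to0$ and $\varrho(x_j)/r_j\to0$. Choose $y_j$ in the ball that minimizes $\varrho(y)/(r_j-\operatorname{dist}(x_j,y))$ up to a factor $2$. Rescale so that $\varrho(y_j)=1$. Then $\varrho\ge1/4$ on balls about $y_j$ whose radii tend to infinity. The limit is complete and flat and has Euclidean volume growth, so it is $\mathbb C^2$. A holomorphic chart on a ball persists under smooth small deformations of the complex structure. Hence $\varrho(y_j)\ge2$ for large $j$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:limit}
Consider pointed surfaces $(X_j,\Lambda_j\omega_j,x_j)$ with $\omega_j\in\A_{\epsilon_j}$. Assume that either $\Lambda_j\to\infty$, or $\Lambda_j=1$ and $\epsilon_j\to0$. Suppose there are $\Theta,r_0$ such that, for each $R$ and all large $j$, every ball of radius $r\le r_0$ centred in $B(x_j,R)$ has volume at most $\Theta r^4$.

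Then a subsequence converges, together with its volume measures, to a complete cscK orbifold with finitely many singular points. The convergence is $C^{1,1/2}$ outside a finite set $\Sigma$. If $\Lambda_j\to\infty$, the limit is scalar-flat and satisfies $\|f\|_{L^4}\le C\|\nabla f\|_{L^2}$, with $C$ independent of $\Theta$.
\end{lemma}

\begin{proof}
The two volume bounds give a Gromov--Hausdorff limit. Let $\Sigma$ be the finite set where energy at least $\epsilon_0$ concentrates. Outside $\Sigma$, Lemma~\ref{lem:epsreg} applies. No volume concentrates at $\Sigma$. The Sobolev inequality passes to the limit, since points have zero capacity. So (T1) applies at each point of $\Sigma$. The complex structure is parallel and extends over the origin of each chart.

It remains to see that only one cone meets at each point. Take a small sphere in each cone. In $X_j$ these spheres correspond to strictly pseudoconvex hypersurfaces which together bound a connected domain. Such a domain is a modification of a Stein surface, so its boundary is connected.
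\end{proof}

\subsection{Volume growth}

\begin{proposition}\label{prop:volume}
There is $\Theta$, depending only on $P$, such that $\vol B(x,r)\le\Theta r^4$ for all $x$ and $r$.
\end{proposition}

\begin{proof}
We may assume $r\le1$. We start with two observations.

A scalar-flat K\"ahler metric satisfies $\Delta|\Ric|\ge-C|\Rm||\Ric|$. Multiply by $\chi^2|\Ric|$, where $\chi$ is a cut-off function, and use the Sobolev inequality. This gives $\eta\in(0,\epsilon_0]$ such that any blow-up limit in Lemma~\ref{lem:limit} with $\int|\Rm|^2\le\eta$ is Ricci-flat.

Next, by the lower volume bound and a chain of balls along geodesics, we have:
\begin{itemize}
\item[$(*)$] if all balls of radius $s$ centred in $B(x,Rs)$ have volume at most $\Theta s^4$, then $\vol B(x,Rs)\le C(\Theta,R)s^4$.
\end{itemize}

Since the total energy is bounded, it suffices to prove the following by induction on $m$:
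\begin{itemize}
\item[$(V_m)$] $e(x,2r)\le m\eta$ implies $\vol B(x,r)\le\Theta_mr^4$.
\end{itemize}
Lemma~\ref{lem:epsreg} and $(*)$ give $(V_1)$. Assume $(V_m)$, and suppose that $e(x_j,2r_j)\le(m+1)\eta$ while $\vol B(x_j,r_j)/r_j^4\to\infty$.

Let $s(y)=\inf\{s:e(y,s)\ge m\eta\}$. Choose $y_j\in B(x_j,2r_j)$ minimizing $s(y)/(2r_j-\operatorname{dist}(x_j,y))$, and put $s_j=s(y_j)$. The minimum tends to zero, since otherwise $(V_m)$ and $(*)$ bound the volume ratio. In particular $B(x_j,2r_j)\setminus B(y_j,s_j)$ has energy at most $\eta$. If $\operatorname{dist}(x_j,y_j)\ge3r_j/2$ along a subsequence, then $(V_1)$ and $(*)$ bound the volume ratio. So $y_j\in B(x_j,3r_j/2)$, and $s(y)\ge s_j/2$ on $B(y_j,r_j/4)$.

By $(V_m)$, Lemma~\ref{lem:limit} applies at $y_j$ at the scale $s_j$. By (T2), balls about the base point of the limit have volume at most $\theta_0R^4$. We may take $\theta_0\ge\pi^2/2$. Let $t_j$ be the least $t\ge s_j$ with $\vol B(y_j,t)\ge2\theta_0t^4$, or $\infty$ if there is none. Then $t_j/s_j\to\infty$.

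Suppose $t_j\ge cr_j$ along a subsequence, with $0<c<1/4$. A ball of radius $cr_j/8$ centred in $B(x_j,r_j)$ either lies in $B(y_j,cr_j)$ or is covered by $(V_1)$. Then $(*)$ bounds the volume ratio. Hence $t_j/r_j\to0$.

Now consider a ball $B(y,r)$ with $y\in B(y_j,r_j/4)$ and $r\le t_j/10$. If $r\le s_j/4$, then $(V_m)$ applies to it. If $B(y,2r)$ misses $B(y_j,s_j)$, then $(V_1)$ applies. Otherwise it lies in $B(y_j,7r)$, whose volume is at most $2\theta_0(7r)^4$. So Lemma~\ref{lem:limit} applies at the scale $t_j$. The limit has energy at most $\eta$, hence is Ricci-flat. Its unit ball has volume $2\theta_0>\pi^2/2$. This contradicts Bishop's inequality.
\end{proof}

\subsection{Convergence in a Hilbert scheme}
Let $z\in Z$, and let $\omega$ be a smooth or orbifold metric on $X_z$ in $c_1(L)$. It determines an $L^2$ inner product on $H^0(X_z,L)$, up to scale. The elements $g\in G$ that make the coordinates of $gX_z$ orthonormal, up to a common factor, form a coset
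\[
\Phi(z,\omega)=\K g\in\K\backslash G .
\]
We call this coset the \emph{frame} of $\omega$, and $gz$ a \emph{Bergman point} of $\omega$. The frame depends continuously on $\omega$. If $\rho$ is the Bergman function, then $g^*\FS=\omega+dd^c\log\rho$. Let $\CC\subset Z$ be the set of Bergman points of all orbifold cscK metrics.

\begin{theorem}\label{thm:compact}
The exponent $k$ can be chosen, depending only on $P$, so that the following holds. Let $z_j\in H$ and $\omega_j\in\A_{\epsilon_j}(z_j)$ with $\epsilon_j\to0$. After passing to a subsequence, $(X_{z_j},L,\omega_j)$ converges to a polarized cscK orbifold $(Y,L_Y,\omega_Y)$. The Bergman points of $\omega_j$ converge in $Z$ to a Bergman point of $\omega_Y$, and $\sup|\log\rho_j|$ is bounded.
\end{theorem}

\begin{proof}
The first part follows \cite[\S4]{ZZ}. Lemma~\ref{lem:limit} and Proposition~\ref{prop:volume} give $(Y,\omega_Y)$. The lower volume bound controls the orders of its local groups. Outside $\Sigma$ the Hermitian line bundles subconverge, because their local potentials are bounded. On a punctured orbifold chart, the limit differs from a bundle with smooth curvature by a flat bundle. That bundle is trivial, since the punctured chart is simply connected. So the limit extends to an orbifold line bundle $L_Y$. A power depending only on $P$ is a line bundle, and it is ample by \cite{Ba}.

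Since volumes and scalar curvatures converge, $L_Y^2=L^2$ and $K_Y\cdot L_Y=K_X\cdot L<0$. Thus $h^2(\mathcal O_Y)=h^0(K_Y)=0$, and so $\chi(\mathcal O_Y)\le1=\chi(\mathcal O_X)$. By Riemann--Roch for rational singularities, $\chi(Y,mL_Y)\le P(m)$ for divisible $m$.

For the reverse inequality, Moser iteration bounds the sup norm of a section of $mL$ by its $L^2$ norm. This uses only the Sobolev inequality. No volume concentrates at $\Sigma$, so orthonormal bases converge to orthonormal sets of sections on $Y$. Hence $\chi(Y,mL_Y)=P(m)$.

Normal polarized surfaces with a given Hilbert polynomial form a bounded family \cite[Theorem 2.1.2]{Ko1}. So for a uniform $k$, the bundle $kL$ and its powers are very ample, without higher cohomology, on all members of $\mathcal K(P)$ and on all limits $Y$. We replace $L$ by $kL$. Orthonormal bases now converge to an orthonormal basis, which embeds $Y$. Any limit of the Bergman points in the Hilbert scheme contains this copy of $Y$ as a closed subscheme. The two have the same Hilbert polynomial, so they are equal.

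We have already bounded $\rho_j$ from above. Outside $\Sigma$ it converges to the positive Bergman function of $Y$. Let $x\in\Sigma$. Choose a unit section $s$ on $Y$ that does not vanish on the closure of a small ball $D$ about $x$, and unit sections $s_j\to s$. Let $D_j$ be the corresponding domain in $X_{z_j}$. The zero divisor of $s_j$ is ample, hence connected. It misses $\partial D_j$ and has points outside $D_j$, so it misses $D_j$. Thus $-\log|s_j|^2$ is psh on $D_j$. By the maximum principle, $\rho_j\ge\min_{\partial D_j}|s_j|^2\ge c>0$ on $D_j$.
\end{proof}

A diagonal argument gives the form in which we use this theorem.

\begin{corollary}\label{cor:compact}
The limits of Bergman points in Theorem~\ref{thm:compact} form a compact set $\CC_0\subset\CC$. For every compact neighbourhood $\mathcal N$ of $\CC_0$ in $Z$ there are $\epsilon,C>0$ such that every $\omega\in\A_\epsilon(z)$, $z\in H$, has its Bergman points in $\mathcal N$ and satisfies $|\log\rho|\le C$.
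\end{corollary}

\section{The CM line bundle and cscK orbifolds}\label{sec:CM}

\subsection{A norm on the CM line bundle}
We use Paul's description of the Mabuchi energy by resultants \cite{Pa}, in a form that extends to normal surfaces. For $z\in Z$, let $R_z$ be the Chow form of $X_z$. Let $X_z^\sharp\subset\PP^N\times\PP(\Lambda^3\mathbb C^{N+1})$ be the closure of the graph of the Gauss map. Let $D_z(s,l_1,l_2)$ be the resultant on $X_z^\sharp$ of a linear form $s$ on the second factor and two linear forms $l_1,l_2$ on the first. Its degrees depend only on $P$.

Suppose $z_j\in H$ tends to $z$. The cycles $X_{z_j}^\sharp$ have bounded degree. Any limit of them is $X_z^\sharp$ plus a cycle lying over the finitely many singular points. A cycle of the latter kind contributes a constant to the resultant. So $z\mapsto[D_z]$ is continuous on $Z$ and regular on $H$. Since $Z$ is weakly normal, it is a morphism. Put
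\[
\lambda=D^*\mathcal O(1)-(3-\tfrac23\mu)\,R^*\mathcal O(1).
\]
On $H$ this is the Deligne pairing $\langle K,L,L\rangle+\frac23\mu\langle L,L,L\rangle$. Up to a positive multiple, that is the CM line bundle.

Let $\Mah(F)$ be the average of $\log|F|^2$ over the product of the unit spheres. It is finite and continuous on nonzero forms. So $\nu=\Mah(D)-(3-\frac23\mu)\Mah(R)$ is the logarithm of a continuous squared norm on $\lambda^{-1}$.

\begin{lemma}\label{lem:norm}
For $z\in Z$, nonzero $\hat z\in\lambda_z^{-1}$ and $g\in G$, we have
$\nu(g\hat z)-\nu(\hat z)=V\,M(\FS,g^*\FS)$ on $X_z$.
\end{lemma}

\begin{proof}
Write $\omega=\FS$, $\varphi_g=\log(|gx|^2/|x|^2)$ and $\omega_g=g^*\omega$. The corresponding potential on the second factor of $X_z^\sharp$ is $\log(\omega_g^2/\omega^2)+3\varphi_g$. The change of metric formula for resultants \cite{Zh} gives
\[
\Mah(gR_z)-\Mah(R_z)=3VE(\varphi_g),
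\]
\[
\Mah(gD_z)-\Mah(D_z)=\int\Big(\log\frac{\omega_g^2}{\omega^2}+3\varphi_g\Big)\omega_g^2+\int\varphi_g\,\theta\wedge(\omega+\omega_g).
\]
Substitute $\theta=3\omega-\Ric(\omega)$ and compare with \eqref{mabuchi}.
\end{proof}

Put $\ell(g)=\log(\|g\|^2\|g^{-1}\|^2)$. This is a proper function on $G$.

\begin{lemma}\label{lem:size}
If $z$ and $gz$ lie in a fixed compact subset of $Z$, then on $X_z$
\[
\osc\varphi_g\le\ell(g)\le I(\varphi_g)+C\le C\,d(\FS,g^*\FS)+C .
\]
\end{lemma}

\begin{proof}
The first inequality is clear, and the last follows from (F1). For a unit linear form $l$, the integral $\int_{X_z}\log(|l(x)|^2/|x|^2)\FS^2$ equals $\Mah(R_z(l,\cdot,\cdot))-\Mah(R_z)$ up to a constant. The form $R_z(l,\cdot,\cdot)$ is nonzero, since $X_z$ is irreducible and nondegenerate. So the integral is bounded below on compact sets. There is a unit $l$ with $|gx|\ge\|g\|\,|l(x)|$. Hence $\int\varphi_g\MA(0)\ge\log\|g\|^2-C$. The same argument for $g^{-1}$ on $X_{gz}$ gives $-\int\varphi_g\MA(\varphi_g)\ge\log\|g^{-1}\|^2-C$. Add the two inequalities.
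\end{proof}

\subsection{Rigidity}
For smooth surfaces the consequences of the next proposition are contained in \cite{BB,BDL2}. We give a direct proof that applies to orbifolds.

\begin{proposition}\label{prop:rigid}
Let $c$ be a cscK point, with cscK metric $\omega$.
\begin{enumerate}[(a)]
\item $M(\varphi)\ge0$ for every bounded $\omega$-psh function $\varphi$.
\item For each $A$ there is $\delta>0$ with the following property. Suppose that $d=d(\omega,\omega_\varphi)$ is the minimum of $d(\gamma^*\omega,\omega_\varphi)$ over $\gamma\in G_c$, and that $\osc\varphi\le Ad$. Then $M(\varphi)\ge\delta\min(d,d^2)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $dm=\omega^2/V$. Since $\omega$ is cscK, integration by parts gives
\begin{equation}\label{quadratic}
M(u)=\Ent(u)+\frac1V\int du\wedge d^cu\wedge\big(\Ric(\omega)-\tfrac43\mu\,\omega-\tfrac23\mu\,\omega_u\big).
\end{equation}
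The second term is bounded in absolute value by $CI(u)$, because $VI(u)=\int du\wedge d^cu\wedge(\omega+\omega_u)$. Pinsker's inequality gives $I(u)\le\|u\|_\infty\sqrt{2\Ent(u)}$. Therefore
\begin{equation}\label{pinsker}
M(u)\ge\tfrac12\Ent(u)-C\|u\|_\infty^2 .
\end{equation}
Along the geodesic from $0$ to $\varphi$, (F1) and (F2) give $tM(\varphi)\ge M(u_t)\ge-Ct^2$. Letting $t\to0$ proves (a).

Suppose (b) fails for $\varphi_i$ and $\delta_i\to0$, with distances $d_i>0$. Normalize $E(\varphi_i)=0$. Let $u_i$ be the point at distance $t_i=\sqrt{\delta_i}\min(1,d_i)$ from $0$ on the geodesic to $\varphi_i$. Put $f_i=u_i/t_i$ and $\MA(u_i)=h_i\,dm$. Then $|f_i|\le A$, and $M(u_i)\le\sqrt{\delta_i}\,t_i^2$ by convexity. By \eqref{pinsker}, both $\Ent(u_i)$ and $I(u_i)$ are $O(t_i^2)$. After passing to a subsequence, $f_i\to f$ weakly in $W^{1,2}$ and almost everywhere.

\emph{The entropy term.} We have $x\log x-x+1\ge(\sqrt x-1)^2$, and the ratio of the two sides tends to $2$ as $x\to1$. So $2(\sqrt{h_i}-1)/t_i$ subconverges weakly in $L^2$ to some $q$. Moreover $q_i=(h_i-1)/t_i$ is uniformly integrable and tends weakly to $q$, and
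\[
\liminf t_i^{-2}\Ent(u_i)\ge\frac12\int q^2dm .
\]
Now $q_i\omega^2=2\omega\wedge dd^cf_i+t_i(dd^cf_i)^2$. For smooth $\zeta$ we have $\int\zeta(dd^cf_i)^2=-\int df_i\wedge d^cf_i\wedge dd^c\zeta=O(1)$. Hence $q=\Delta f$, and $f\in W^{2,2}$.

\emph{The gradient terms.} By uniform integrability,
\[
\int df_i\wedge d^cf_i\wedge(\omega+\omega_{u_i})=-V\!\int f_iq_i\,dm\ \longrightarrow\ -V\!\int f\Delta f\,dm=2\int df\wedge d^cf\wedge\omega .
\]
We claim that each of the two summands on the left has lower limit at least $\int df\wedge d^cf\wedge\omega$. For the first this is weak lower semicontinuity. For the second, expand the inequality $\int d(f_i-\zeta)\wedge d^c(f_i-\zeta)\wedge\omega_{u_i}\ge0$ with $\zeta$ smooth. In the terms containing $\zeta$, integration by parts shows that $\omega_{u_i}$ can be replaced by $\omega$ with an error $O(t_i)$. Then let $\zeta\to f$ in $W^{1,2}$. This proves the claim. So both summands converge to $\int df\wedge d^cf\wedge\omega$, and $f_i\to f$ strongly in $W^{1,2}$.

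Divide \eqref{quadratic} by $t_i^2$ and pass to the limit:
\[
0\ge\frac12\int(\Delta f)^2dm+\frac1V\int df\wedge d^cf\wedge(\Ric(\omega)-2\mu\omega).
\]
By Bochner's formula, the right side is a positive multiple of $\int|\bar\partial\nabla^{1,0}f|^2dm$. Thus $f$ is smooth and its gradient is real holomorphic. Also $\int f\,dm=0$, because $E(u_i)=0$ and $I(u_i)=O(t_i^2)$.

The flow of a constant multiple of $\nabla f$ gives $\gamma_t\in G_c$ with $\gamma_t^*\omega=\omega_{w_t}$, where $E(w_t)=0$ and $w_t=tf+O(t^2)$. Since $f_i\to f$ boundedly and $h_i\to1$ in $L^1$, (F1) gives $d(\omega_{u_i},\gamma_{t_i}^*\omega)=o(t_i)$. Therefore
\[
d(\gamma_{t_i}^*\omega,\omega_{\varphi_i})\le d_i-t_i+o(t_i)<d_i .
\]
This contradicts the minimality of $d_i$.
\end{proof}

\begin{corollary}\label{cor:rigid}
Let $c$ be a cscK point.
\begin{enumerate}[(1)]
\item The cscK metric on $X_c$ is unique up to $G_c$. If $c\in\CC$, then $\CC\cap Gc=\K c$.
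\item There is a slice $W$ at $c$ on which a power of $\lambda$ has an invariant section with no zeros. Every cscK point of $W$ has closed $G_c$-orbit.
\item Every cscK point in $\overline{Gc}$ lies in $Gc$.
\end{enumerate}
\end{corollary}

From now on slices are chosen as in (2).

\begin{proof}
By Lemma~\ref{lem:size}, the function $\gamma\mapsto d(\gamma^*\omega,\omega')$ is proper on $G_c$ for any $\omega'$ with bounded potential. So it attains its minimum. If $\omega'$ is cscK, then $M(\omega,\omega')=0$, by (a) applied to both metrics. Then (b) shows that the minimum is zero. This proves (1).

By the cocycle identity, $M(\FS,\gamma^*\FS)=M(\omega,\gamma^*\omega)=0$ for $\gamma\in G_c$. By Lemma~\ref{lem:norm}, $G_c$ acts on the fibre of $\lambda$ by a unitary character, which must have finite order. Since $G_c$ is reductive, a power of $\lambda$ has an invariant section on $W$ that is nonzero at $c$. Remove its zero set from $W$.

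Let $w\in W$ be a cscK point with metric $\omega_w$, and suppose $h_iw\to w'$ in $W$ with $h_i\in G_c$. The invariant section and Lemma~\ref{lem:norm} show that $M(\omega_w,h_i^*\FS)$ is bounded. Multiply $h_i$ on the right by an automorphism of $X_w$ to obtain $g_i\in G$ that minimizes $d_i=d(\omega_w,g_i^*\FS)$. This does not change $M$. By Lemma~\ref{lem:size}, the potential of $g_i^*\FS$ has oscillation at most $Cd_i+C$. By (b), $d_i$ is bounded. So $g_i$ is bounded, and $X_{w'}$ lies in the $G$-orbit of $X_w$. An \'etale map preserves the dimensions of orbits. Hence $w'$ is not in the boundary of $G_cw$. This proves (2).

For (3), let $c'\in\overline{Gc}$ be a cscK point, with slice $W'$. The preimage of $Gc$ in $W'$ is a finite union of orbits. It is closed by (2), and $c'$ lies in its closure.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:YTD}(1)}\label{sec:YTD}
A cscK manifold is K-polystable by \cite{BDL2}. For the converse, let $z\in H$ be K-semistable. By Proposition~\ref{prop:continuum}, $\A_\epsilon(z)$ is nonempty for every $\epsilon>0$. By Theorem~\ref{thm:compact}, $\overline{Gz}$ contains a cscK point $c$.

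In a slice at $c$, the preimage of $Gz$ is a finite union of orbits and accumulates at $c$. By the Hilbert--Mumford criterion, there are a point $w$ in it and a one-parameter subgroup $\alpha$ of $G_c$ with $\alpha(t)w\to c$. This is a test configuration for $X_z$ with normal central fibre $X_c$. The invariant section and Lemma~\ref{lem:norm} show that $M(\FS,\alpha(t)^*\FS)$ is bounded. By (F4), the Donaldson--Futaki invariant is zero.

If $X_z$ is K-polystable, the test configuration is a product. So $(X_z,L)\cong(X_c,L)$. This surface is smooth, so the orbifold cscK metric is a smooth metric. \qed

\section{Smoothings of a cscK orbifold}\label{sec:smoothing}

Throughout this section $c\in\CC$. We do not assume that $c$ is a limit of smooth cscK metrics.

\subsection{The Mabuchi energy of nearby fibres}

\begin{proposition}\label{prop:lower}
For every $\delta>0$ there is a constant $C_\delta$ such that
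\[
M(\FS,\FS+dd^c\varphi)\ge-\delta\osc\varphi-C_\delta
\]
for all $z\in H$ sufficiently close to $c$ and all K\"ahler potentials $\varphi$ on $X_z$.
\end{proposition}

\begin{proof}
Write $\omega=\FS$, so that
\begin{equation}\label{gaussform}
M(u)=\Ent(u)+\frac1V\int u\,(\theta-3\omega)\wedge(\omega+\omega_u)+2\mu E(u).
\end{equation}
By \eqref{mass}, the last two terms are bounded by $C\|u\|_\infty$, uniformly in $z$.

If the statement fails, there are $z_j\to c$ and $\varphi_j$ on $X_j=X_{z_j}$ with $\sup\varphi_j=0$ and $M(\varphi_j)<-\delta\osc\varphi_j-j$. Then $\osc\varphi_j\to\infty$. Fix $R>0$, and let $u_j$ be the point at time $R/\osc\varphi_j$ on the geodesic from $0$ to $\varphi_j$. Then $|u_j|\le R$ and $M(u_j)\le-\delta R$. In particular $\Ent(u_j)$ is bounded. We will produce a bounded $u$ on $X_c$ with $M(u)\le-\delta R$. For large $R$ this contradicts Proposition~\ref{prop:rigid}(a).

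Near a smooth point of $X_c$, the surfaces $X_j$ are converging holomorphic graphs over one ball. In these charts, a subsequence of $u_j$ converges in $L^1_{\mathrm{loc}}$ and almost everywhere. The limit extends to a bounded $\omega$-psh function $u$ on $X_c$. The densities $\omega_{u_j}^2/\omega^2$ are uniformly integrable, so they subconverge weakly to some $h$. Small neighbourhoods of the singular points have small Fubini--Study volume in $X_j$. Hence they carry little of the mass of $\MA(u_j)$.

By \cite{CGZ} there are smooth $\omega$-psh functions $\psi_k$ on $\PP^N$ that decrease to $u$ on $X_c$. After taking a regularized maximum with $-R-2$, we may assume they are uniformly bounded. On $X_j$ we have $I(u_j,\psi_k)=\int(\psi_k-u_j)(\MA(u_j)-\MA(\psi_k))$. Uniform integrability and $\psi_k\ge u$ give
\[
\limsup_j I(u_j,\psi_k)\le\frac1V\int_{X_c}(\psi_k-u)\,h\,\omega^2 .
\]
The right side tends to zero as $k\to\infty$. By \cite[Lemma 1.9]{BBEGZ},
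\[
\int d(u_j-\psi_k)\wedge d^c(u_j-\psi_k)\wedge\omega\le C(R)\,I(u_j,\psi_k)^{1/2}.
\]
Hence $u_j\to u$ in $W^{1,2}_{\mathrm{loc}}(X_c^{\mathrm{reg}})$.

We now use the identities $(dd^cu)^2=-dd^c(du\wedge d^cu)$ and $u\,dd^cu=\frac12dd^cu^2-du\wedge d^cu$. They show that $\omega_u^2=h\omega^2$ and that $u_j\omega_{u_j}\to u\omega_u$ weakly on $X_c^{\mathrm{reg}}$. By uniform integrability, also $u_j\omega_{u_j}^2\to u\omega_u^2$.

Each of the positive measures $\theta\wedge\omega$, $\theta\wedge\omega_{u_j}$, $\omega^2$, $\omega\wedge\omega_{u_j}$ and $\omega_{u_j}^2$ has the same total mass as its limit on $X_c^{\mathrm{reg}}$. For the first two this is \eqref{mass}, as $K\cdot L$ and $L^2$ are determined by the Hilbert polynomial. So no mass escapes to the singular points, and the last two terms of \eqref{gaussform} converge. The entropy is lower semicontinuous. Thus $M(u)\le-\delta R$.
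\end{proof}

\begin{corollary}\label{cor:dense}
Every point of $H\cap U$ is K-semistable. In an irreducible component of $Z$ that contains $c$, the smooth K-semistable points contain the complement of a countable union of proper subvarieties. In particular they are dense in that component.
\end{corollary}

\begin{proof}
By (F4) and Proposition~\ref{prop:lower}, smooth surfaces close to $c$ have no test configuration with a prescribed exponent, prescribed weights and a prescribed negative Donaldson--Futaki invariant. The first statement follows, since the orbit of a point of $U$ accumulates at a point of $\CC$.

The component is defined over $\overline{\mathbb Q}$. Consider its points that lie in no proper subvariety defined over $\overline{\mathbb Q}$. They belong to $H$, they accumulate at $c$, and $\mathrm{Aut}(\mathbb C/\overline{\mathbb Q})$ permutes them transitively. If one of them were unstable, all would be destabilized by test configurations with the same numerical data. This is impossible.
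\end{proof}

\subsection{Almost cscK metrics on nearby fibres}
Let $W$ be a slice at $c$. Fix relatively compact open neighbourhoods $\mathcal V$ of $1$ in $G$ and $O$ of $c$ in $W$. For $w\in W$ define an open subset of $\K\backslash G$ by
\[
\Omega(w)=\{\K ah:\ a\in\mathcal V,\ h\in G_c,\ hw\in O\}.
\]

\begin{lemma}\label{lem:tame}
Let $w_j\to c$ in $W$ with $X_{w_j}$ smooth, and let $\omega_j\in\A_{\epsilon_j}(w_j)$ with $\epsilon_j\to0$. Suppose $\Phi(w_j,\omega_j)=\K a_jh_j$, where $a_j$ is bounded in $G$, $h_j\in G_c$, and $h_jw_j$ is bounded in $W$. Then $\Phi(w_j,\omega_j)\in\Omega(w_j)$ for large $j$.
\end{lemma}

\begin{proof}
It suffices to argue along subsequences, so assume $a_j\to a$ and $h_jw_j\to w'$. Then $\pi(w')=\pi(c)$, and $aw'\in\CC$ by Theorem~\ref{thm:compact}. By Corollary~\ref{cor:rigid}(2) the orbit of $w'$ is closed, so $w'=c$. By Corollary~\ref{cor:rigid}(1), $a=\kappa\gamma$ with $\kappa\in\K$ and $\gamma\in G_c$. Now
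\[
\K a_jh_j=\K(\kappa^{-1}a_j\gamma^{-1})(\gamma h_j),\qquad\kappa^{-1}a_j\gamma^{-1}\to1,\qquad\gamma h_jw_j\to c.\qedhere
\]
\end{proof}

\begin{theorem}\label{thm:key}
There are $\epsilon>0$ and a neighbourhood $O'$ of $c$ in $W$ such that $\Phi(w,\omega)\in\Omega(w)$ whenever $w\in O'$ is smooth and K-semistable and $\omega\in\A_\epsilon(w)$.
\end{theorem}

\begin{proof}
We first choose $\epsilon_1>0$ so small that Corollary~\ref{cor:compact} applies to $\A_{2\epsilon_1}$ and the following hold.
\begin{enumerate}[(i)]
\item For smooth $w$ close to $c$, no metric in $\A_{2\epsilon_1}(w)$ has its frame in $\partial\Omega(w)$.
\item A point of $Gc$ that is a limit of Bergman points of metrics in $\A_{2\epsilon_1}$ lies in $\K\mathcal Vc$.
\end{enumerate}
A frame in $\overline{\Omega(w)}$ has the form $\K ah$ with $a\in\overline{\mathcal V}$ and $hw\in\overline O$. So (i) follows from Lemma~\ref{lem:tame}. For (ii), as $\epsilon_1\to0$ the points in question accumulate only on $\CC\cap\overline{Gc}$. This set is $\K c$ by Corollary~\ref{cor:rigid}, and $\K\mathcal Vc$ is a neighbourhood of it in $Gc$.

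Let $w_j\to c$ be smooth and K-semistable, and let $\omega_j\in\A_{\epsilon_j}(w_j)$ with $\epsilon_j\to0$. We must show that $\Phi(w_j,\omega_j)\in\Omega(w_j)$ along a subsequence. Apply Proposition~\ref{prop:continuum} on $X_{w_j}$, with parameter $\epsilon_1$ and base metrics $\FS$ and $\omega_j$. We obtain a connected set in $\A_{2\epsilon_1}(w_j)$ with two distinguished members $\omega_j'$ and $\omega_j''$.

\emph{The first end.} Let $\K g_j$ be the frame of $\omega_j'$, and put $d_j=d(\FS,\omega_j')$. By Corollary~\ref{cor:compact} and Lemma~\ref{lem:size}, both $\ell(g_j)$ and the oscillation of the potential of $\omega_j'$ are at most $C_0(d_j+1)$. Proposition~\ref{prop:lower} with $\delta=\epsilon_1/2C_0$ and \eqref{penal} give
\[
-\tfrac12\epsilon_1(d_j+1)-C_\delta\le M(\FS,\omega_j')\le2\epsilon_1-\epsilon_1d_j .
\]
So $d_j$ is bounded, and we may assume $g_j\to g$. By (ii), $g=\kappa a\gamma$ with $\kappa\in\K$, $a\in\mathcal V$ and $\gamma\in G_c$. Since $\gamma w_j\to c$, we have $\K g_j\in\Omega(w_j)$ for large $j$. By (i) and connectedness, the frame of $\omega_j''$ also lies in $\Omega(w_j)$.

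\emph{The second end.} By (F3) and \eqref{penal}, $(\epsilon_1-\epsilon_j)\,d(\omega_j,\omega_j'')\le2\epsilon_1$. So this distance is bounded. By Corollary~\ref{cor:compact} and Lemma~\ref{lem:size}, the frames of $\omega_j$ and $\omega_j''$ have representatives that differ on the left by a bounded element of $G$. Hence $\omega_j$ satisfies the hypothesis of Lemma~\ref{lem:tame}, and its frame lies in $\Omega(w_j)$.
\end{proof}

By Corollary~\ref{cor:dense} and Proposition~\ref{prop:continuum}, sequences $(w_j,\omega_j)$ as in this proof exist. Since $\mathcal V$ and $O$ are arbitrary, their Bergman points converge to $\K c$. Hence $\CC=\CC_0$, and \emph{$\CC$ is compact}.

\section{The moduli space}\label{sec:moduli}

Define $\Mb=\CC/\K$. It is a compact Hausdorff space. By Corollary~\ref{cor:rigid}(1), its points are the orbits of cscK points.

\subsection{Charts}

\begin{proposition}\label{prop:chart}
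Let $c\in\CC$, with slice $W$. For a sufficiently small open neighbourhood $Q'$ of $\pi(c)$ in $Q$:
\begin{enumerate}[(1)]
\item every closed orbit over $Q'$ consists of cscK points, and their Bergman points tend to $\K c$ as $Q'$ shrinks;
\item the map $G\times^{G_c}\pi^{-1}(Q')\to Z$ is a biholomorphism onto an open set $U_c$.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose small $\mathcal V$ and $O$, and take $\epsilon$ and $O'$ from Theorem~\ref{thm:key}. By Corollary~\ref{cor:dense}, we may assume that smooth K-semistable points are dense in $O'$. Choose $Q'$ so that every orbit over it meets $O'$.

(1) Let $w\in O'$ lie over $q\in Q'$. Choose smooth K-semistable $w_j\to w$ and metrics in $\A_{1/j}(w_j)$. Their frames are $\K a_jh_j$ with $a_j\in\mathcal V$ and $h_jw_j\in O$. In the limit we obtain $a\in\overline{\mathcal V}$ and $w'\in\overline O$ with $\pi(w')=q$ and $aw'\in\CC$. The orbit of $w'$ is closed by Corollary~\ref{cor:rigid}(2), so it is the closed orbit over $q$. The second assertion holds because $\mathcal V$ and $O$ are arbitrary.

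(2) We first note the following, for $\mathcal V$ and $O$ small. If $b\in\mathcal V^{-1}\K\mathcal V$ and $w,w'\in O$ satisfy $bX_w=X_{w'}$, then $[b,w]=[1,w']$. Indeed, as $\mathcal V$ and $O$ shrink, $b$ approaches $\K\cap G_c$. So both points approach $[1,c]$, where the \'etale map is locally injective.

Now let $w,w'\in O'$ be smooth and K-semistable, with $gX_w=X_{w'}$. Apply Theorem~\ref{thm:key} at both points to one metric in $\A_\epsilon(w)$. This gives $\K ah=\K a'h'g$, with $a,a'\in\mathcal V$ and $hw,h'w'\in O$. The previous paragraph applies to $b=h'gh^{-1}$, and shows that $[g,w]=[1,w']$. So the map is injective over the smooth K-semistable points. They are dense in its image, and the map is a local biholomorphism. Hence it is injective.
\end{proof}

Each $U_c$ is contained in $U$, and these sets cover $U$. So $U$ is open in the Euclidean topology.

For $z\in U$, the set $\CC\cap\overline{Gz}$ is a single $\K$-orbit. To see this, let $c$ and $c'$ belong to it. Choose smooth K-semistable $z_j\to z$ so quickly that suitable translates of $z_j$ tend to $c$, and other translates tend to $c'$. Choose $\omega_j\in\A_{1/j}(z_j)$. By Theorem~\ref{thm:key}, the Bergman points of $\omega_j$ tend both to $\K c$ and to $\K c'$.

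We therefore have a $G$-invariant map $p:U\to\Mb$. It is continuous at the points of $\CC$ by Proposition~\ref{prop:chart}(1), and hence everywhere by invariance. On $U_c$ it factors through $Q'$. By Proposition~\ref{prop:chart}, the induced map is a homeomorphism from $Q'$ onto the open set $(\CC\cap U_c)/\K$, whose preimage under $p$ is $U_c$.

Give $\Mb$ the sheaf of invariant holomorphic functions on $U$. In each chart this is the structure sheaf of $Q'$. Thus $\Mb$ is a compact reduced complex space. By Corollary~\ref{cor:rigid}(2) and compactness, a power of $\lambda$ descends to a line bundle $\Lambda$ on $\Mb$.

\subsection{Ampleness}

\begin{proposition}\label{prop:ample}
The line bundle $\Lambda$ is ample. In particular $\Mb$ is projective.
\end{proposition}

\begin{proof}
For a cscK point $z$ with metric $\omega_z$, put
\[
\psi(\hat z)=\nu(\hat z)+V\,M(\FS,\omega_z).
\]
By Lemma~\ref{lem:norm} and the cocycle identity, $\psi$ is $G$-invariant. So it defines a metric on $\Lambda^{-1}$. By Proposition~\ref{prop:rigid}(a), $\psi\le\nu$. Since $\CC$ is compact, the local weights of $\psi$ are bounded above. Let $B\subset\Mb$ be an irreducible subvariety of positive dimension. We show that $\Lambda|_B$ is big.

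\emph{Step 1: families over a general point.} Each $Q$ has a finite stratification by the stabilizer type of the closed orbit. Also, $Z$ has a finite invariant stratification such that, over each stratum, either no fibre is an orbifold or the universal family is analytically locally trivial. This follows by Noetherian induction, spreading out the quotient singularities of a geometric generic fibre.

So, locally on $B$ and outside a proper analytic subset, $B$ lifts to a holomorphic family $f:\mathcal X\to T$ of cscK points over a polydisc. This family is locally trivial near the singular points, and its stabilizer in $G$ is constant.

The cscK metrics can be chosen to vary smoothly, after shrinking $T$. Indeed, fix a maximal compact torus in the stabilizer that preserves the cscK metric of one fibre. It acts on all the fibres. On invariant functions, the kernel and cokernel of the linearized equation consist of the Killing potentials of this torus. The implicit function theorem gives a smooth family of metrics whose scalar curvatures are such potentials. They are constant, because the Futaki invariant of every fibre vanishes.

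\emph{Step 2: curvature.} Let $\Omega$ be the curvature of a resulting orbifold smooth metric on $L$ over $\mathcal X$. Let $\Xi$ be the curvature of $K_{\mathcal X/T}$ for the fibrewise volume forms. Let $\Omega_0$ and $\Xi_0=\theta-3\Omega_0$ be the corresponding Fubini--Study objects. Let $\hat z$ be a nonvanishing holomorphic section of $\lambda^{-1}$ over $T$. Averaging the Poincar\'e--Lelong formula over the arguments of $D_z$ and $R_z$ gives
\[
dd^c\nu(\hat z)=f_*\big(\Xi_0\wedge\Omega_0^2+\tfrac23\mu\,\Omega_0^3\big).
\]
In orbifold charts write $\Omega_0=\Omega+dd^cu$ and $\Xi_0=\Xi+dd^cF$. Here $u$ is smooth, and $F$ is the logarithm of the ratio of the fibrewise volume forms. It is integrable, with poles in codimension two. The difference between the last expression and its analogue for $\Omega,\Xi$ is $dd^c$ of
\[
f_*\big(F\,\Omega_0^2+u\,\Xi\wedge(\Omega+\Omega_0)+\tfrac23\mu\,u\,(\Omega^2+\Omega\wedge\Omega_0+\Omega_0^2)\big)=V\,M(\omega_z,\FS).
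\]
Hence
\begin{equation}\label{WP}
dd^c\psi(\hat z)=f_*\big(\Xi\wedge\Omega^2+\tfrac23\mu\,\Omega^3\big).
\end{equation}

Let $\xi$ be the $\Omega$-horizontal lift of a tangent vector of $T$, and put $\phi=\Omega(\xi,\bar\xi)$. On this vector, \eqref{WP} equals
\[
\int\big(\Xi(\xi,\bar\xi)+(2\mu-S)\phi\big)\omega_z^2=\int\Xi(\xi,\bar\xi)\,\omega_z^2 .
\]
Up to a positive normalizing factor, $\Xi(\xi,\bar\xi)$ is $|\bar\partial\xi|^2$ plus a fibrewise Laplacian. This is a pointwise identity, so it holds in the orbifold charts. Thus \eqref{WP} is a positive multiple of the Weil--Petersson form $\int|\bar\partial\xi|^2\omega_z^2$, as in \cite{FS}. It is semipositive, and its null vectors lie in the kernel of the Kodaira--Spencer map.

Suppose it were degenerate at every point of $T$. Then, on an open subset, a nonzero holomorphic vector field would lie in that kernel. It would lift to $\mathcal X$, and its flow would identify the fibres along its integral curves. The polarizations would be identified too, since these rational surfaces have $H^1(\mathcal O)=0$. This contradicts the injectivity of $T\to\Mb$.

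\emph{Step 3: conclusion.} On a resolution of $B$, the weights of $\psi$ are psh outside a proper analytic subset and are bounded above. So they extend as psh functions. We obtain a singular metric on $\Lambda$ with semipositive curvature current, which is smooth and strictly positive on an open set. By Popovici's theorem \cite{Po}, which holds on any compact complex manifold, $\Lambda|_B$ is big.

In particular $\Mb$ is Moishezon, and $\Lambda$ has positive degree on every curve. So $\Lambda$ is nef and big on every $B$, and $\Lambda^{\dim B}\cdot B>0$. The Nakai--Moishezon criterion for algebraic spaces \cite[Theorem 3.11]{Ko2} shows that $\Lambda$ is ample.
\end{proof}

\subsection{Algebraicity}
Let $Z_0$ be the union of the irreducible components of $Z$ that meet $U$, and let $\widetilde Z_0$ be its normalization. Fix a small compact neighbourhood $\mathcal N\subset U$ of $\CC$. Apply Proposition~\ref{prop:lower} with $\delta=1$ at finitely many points of $\CC$, and use Corollary~\ref{cor:compact}. We find $\epsilon_2,C>0$ such that every $\omega\in\A_{2\epsilon_2}(z)$, with frame $\K g$, satisfies
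\begin{equation}\label{bergmanlower}
gz\in\mathcal N,\qquad M(g^*\FS,\omega)\ge-C .
\end{equation}
For an invariant section $\sigma$ of $\lambda^r$, Lemma~\ref{lem:norm} reads
\begin{equation}\label{section}
\log|\sigma|^2(z)=\log|\sigma|^2(gz)+rV\,M(\FS,g^*\FS).
\end{equation}

\begin{proposition}\label{prop:algebraic}
Every holomorphic section of a positive power of $\Lambda$ pulls back to a section that extends algebraically to $\widetilde Z_0$. If an invariant section of a positive power of $\lambda$ on $\widetilde Z_0$ is nonzero at a point, then that point lies over $U$.
\end{proposition}

\begin{proof}
For a smooth K-semistable $z$, let $\omega\in\A_{2\epsilon_2}(z)$ satisfy \eqref{penal} with base $\FS$ and parameter $\epsilon_2$. Let $\K g$ be its frame.

Let $\sigma$ be the pull-back to $U$ of a section of a power of $\Lambda$. By \eqref{penal} and \eqref{bergmanlower},
\[
M(\FS,g^*\FS)=M(\FS,\omega)-M(g^*\FS,\omega)\le C .
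\]
By \eqref{section}, $|\sigma|$ is uniformly bounded on the smooth K-semistable points. So it is bounded on $U$.

By Section~\ref{sec:YTD} and Corollary~\ref{cor:dense}, the closed set $Z_0\setminus U$ is contained in a countable union of proper subvarieties of the components. It is therefore pluripolar, and $\sigma$ extends holomorphically to $\widetilde Z_0$. Choose a normal projective compactification of $\widetilde Z_0$ to which the maps $D$ and $R$ extend. The norm $\nu$ extends continuously to it, so the bounded section $\sigma$ extends as well. By GAGA it is algebraic.

Conversely, let $\sigma$ be an invariant section on $\widetilde Z_0$ with $\sigma(z)\ne0$. Choose smooth K-semistable $z_j\to z$, with $\omega_j$ and $g_j$ as above. The function $|\sigma|$ is bounded over $\mathcal N$. So \eqref{section} and \eqref{bergmanlower} give $M(\FS,\omega_j)\ge-C$. By \eqref{penal}, $d(\FS,\omega_j)$ is bounded. By Corollary~\ref{cor:compact} and Lemma~\ref{lem:size}, $g_j$ is bounded. In the limit, a translate of $z$ lies over $\mathcal N\subset U$.
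\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:moduli}]
Since $\Lambda$ is ample, Proposition~\ref{prop:algebraic} gives the second statement of (3). The first is Section~\ref{sec:YTD} together with Corollary~\ref{cor:dense}. It follows that $U$ is constructible. Being open in the Euclidean topology, it is Zariski open. The map $p$ is holomorphic and is given by rational functions, so it is a morphism.

Let $c\in\CC$, and shrink its slice so that it maps into $U$. The induced morphism $Q\to\Mb$ is a local biholomorphism at $\pi(c)$, so we may assume it is \'etale. Then
\[
G\times^{G_c}W\to U\times_{\Mb}Q
\]
is \'etale, and by Proposition~\ref{prop:chart} it is bijective over $Q'$. The set of points of $Q$ over which it is bijective is constructible. So this set contains a Zariski neighbourhood of $\pi(c)$. Thus, \'etale locally on $\Mb$, the map $p$ is the affine quotient $G\times^{G_c}W\to Q$. Together with Proposition~\ref{prop:ample}, this proves (1). Part (2) follows from the definition of $U$ and Corollary~\ref{cor:rigid}.

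For (4), take a sequence of smooth cscK surfaces. By Theorem~\ref{thm:compact}, every subsequence has a further subsequence along which both the metrics and their Bergman points converge, to the same cscK orbifold. The convergence is smooth outside a finite set by elliptic regularity. By (2), the limiting metric and the limiting point of $\Mb$ determine each other.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:problem}]
The points of $U$ that are singular or have a positive-dimensional stabilizer form a closed invariant set. Its image under the good quotient $p$ is closed. A fibre of $p$ meets this set if and only if its closed orbit does. So the complement of the image is the locus in question. The last statement follows from Theorem~\ref{thm:moduli}(4) and a diagonal argument.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:YTD}(2)]
Section~\ref{sec:YTD} constructs the test configuration for a K-semistable surface. Conversely, suppose a test configuration has a cscK orbifold as its central fibre. For a suitable $k$ it shows that the surface lies in $U$, and Corollary~\ref{cor:dense} applies. Any two central fibres of this kind correspond to the same point of $\Mb$. A lower bound for $M$ implies K-semistability by (F4).

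Finally, let $z\in H\cap U$, and choose an invariant section with $\sigma(z)\ne0$. For $\epsilon\le\epsilon_2$, let $\omega_\epsilon\in\A_{2\epsilon}(z)$ satisfy \eqref{penal} with base $\FS$. By \eqref{bergmanlower} and \eqref{section}, $M(\FS,\omega_\epsilon)\ge-C$. Hence $\epsilon\,d(\FS,\omega_\epsilon)\le C+2\epsilon$. For any K\"ahler metric $\omega'$, (F3) gives
\[
M(\FS,\omega')\ge-C-2\epsilon\,d(\omega_\epsilon,\omega')\ge-3C-4\epsilon-2\epsilon\,d(\FS,\omega').
\]
Let $\epsilon\to0$.
\end{proof}

\section{Discussions and questions}\label{sec:discussion}

\subsection{A degeneration that is not $\mathbb Q$-Gorenstein}

\begin{proof}[Proof of Theorem~\ref{thm:example}]
Let $\mathbb Z_3$ act by $(x,y)\mapsto(\zeta x,\zeta y)$. The product metric descends to $Y$, and $K_Y^2=8/3$. The surface $Y$ has two points of type $\frac13(1,1)$ and two of type $A_2$. Polarize it by $L=-3K_Y$.

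There are no local-to-global obstructions to deforming $Y$ \cite[Proposition 3.1]{HP}. The bundle $L$ extends to every deformation, since $H^2(\mathcal O_Y)=0$. Each of the four singularities has a smooth versal base with smooth general fibre, and has a simultaneous resolution after a finite base change. So a smoothing $X$ has the same $K^2$ as the minimal resolution of $Y$, namely $\frac83-\frac23=2$. On the other hand, $K\cdot L$ and $L^2$ are constant in the family. Hence $(K_X\cdot L)^2/L^2=\frac83$, and \eqref{controlled} holds because $6>\frac{16}3$.

For a suitable $k$, a Bergman embedding of $Y$ therefore defines a point $c\in\CC$. The slice $W$ at $c$ is smooth, and it maps submersively to the product of the four versal bases.

The identity component of $G_c$ is a two-dimensional torus. The involution $\iota(x,y)=(x^{-1},y^{-1})$ acts on this torus by inversion, and exchanges the singular points in pairs. Taking invariants in the tangent space, we see that the fixed locus $W^\iota$ maps submersively to the versal bases of one point from each pair. So there are $w_j\in W^\iota$ with $w_j\to c$ and $X_{w_j}$ smooth.

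Embed $W$ equivariantly in a representation of $G_c$. The set of torus weights that occur in $w_j$ is symmetric about the origin, so the orbit of $w_j$ is closed. By Proposition~\ref{prop:chart}, $X_{w_j}$ is cscK for large $j$. By Theorem~\ref{thm:moduli}(4), these metrics converge to $Y$. Finally, $K^2$ is constant in a $\mathbb Q$-Gorenstein family.
\end{proof}

\subsection{Further questions}
Theorem~\ref{thm:moduli} describes the singular members of $U$ by cscK metrics and by invariant sections of the CM line bundle. We have compared this with stability in the sense of test configurations only for the smooth members. We have also used the weakly normal structure on $Z$, and have not considered surfaces that cannot be smoothed.

\begin{problem}
Is every K-polystable singular surface in $Z$ a cscK point? Does Theorem~\ref{thm:moduli} hold for the scheme structure of the Hilbert scheme, including its components without smooth members?
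\end{problem}

Apart from rationality and the sign of $c_1(X)\cdot L$, condition \eqref{controlled} entered the proofs only through Lemma~\ref{lem:sob}. The toric example of \cite{TZ} shows that some restriction on the polarization is necessary.

\begin{problem}
Determine the polarizations of a del Pezzo surface for which the metrics in $\A_\epsilon$, for small $\epsilon$, satisfy a Sobolev inequality that is uniform over the deformation family.
\end{problem}

\end{document}
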